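\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\Cov}{\operatorname{Cov}}

\title[Polaron measures without infrared conditions]{Polaron measures without infrared conditions: the infinite-volume limit, the central limit theorem and the effective mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

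\begin{document}

\begin{abstract}
We consider Brownian increments in $\R^d$ weighted by
$$
\exp\Big\{\iint_{-T\le s<t\le T}W\big(t-s,\omega(t)-\omega(s)\big)\,\d s\,\d t\Big\},
$$
where $W$ is positive definite in the space variable. For the Fr\"ohlich Polaron, Mukherjee and Varadhan constructed the limit $T\to\infty$ and proved a central limit theorem. We show that the limit exists and is mixing, and that the finite-volume central limit theorem holds, for every such $W$. Nothing is assumed about its decay, singularity or strength. If $W$ comes from a particle coupled linearly to a scalar Bose field, we prove an invariance principle in finite and infinite volume. This includes the massless Nelson model without any cutoff, whose diffusion constant we show to be positive at all couplings. For radial models with a square integrable form factor $v$ and dispersion $\eps(k)\ge c|k|$, we prove that the diffusion constant is the inverse effective mass, and that it is positive if and only if $\int v^2|k|^2\eps^{-3}\,\d k<\infty$.
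\end{abstract}

\maketitle

\section{Motivation and physical background.}

A quantum particle moving through a Bose field carries a cloud of field quanta with it, and is heavier for that reason. When the coupling is linear, the system at total momentum $P\in\R^d$ has the Hamiltonian
$$
H(P)=\tfrac12|P-P_f|^2+\int\eps(k)\,a^\star(k)a(k)\,\d k+\int v(k)\big[a(k)+a^\star(k)\big]\d k .
$$
Here $P_f$ is the field momentum, and the dispersion $\eps\ge0$ and the real form factor $v$ are even. With $E(P)=\inf\operatorname{spec}H(P)$, the \emph{effective mass} of a rotation invariant model is defined by $E(P)-E(0)=|P|^2/(2m_{\rm eff})+o(|P|^2)$. If $\Psi_0$ is the Fock vacuum and $\omega$ is a Brownian path, the Feynman--Kac formula reads
\begin{equation}\label{FK}
\begin{aligned}
\langle\Psi_0,\e^{-TH(P)}\Psi_0\rangle&=\E\Big[\e^{iP\cdot(\omega(T)-\omega(0))}\exp\Big\{\iint_{0\le s<t\le T}W\big(t-s,\omega(t)-\omega(s)\big)\d s\,\d t\Big\}\Big],\\
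W(r,x)&=\int v(k)^2\e^{-\eps(k)r}\cos(k\cdot x)\,\d k .
\end{aligned}
\end{equation}
The two standard examples in $d=3$ are
\begin{align}
&\text{the Fr\"ohlich Polaron:}&&\eps=1,\quad v^2=\frac{\alpha}{2\pi^2|k|^2},&&W(r,x)=\frac{\alpha\e^{-r}}{|x|},\label{Fro}\\
&\text{the massless Nelson model \cite{N64}:}&&\eps=|k|,\quad v^2=\frac{\alpha}{4\pi|k|},&&W(r,x)=\frac{\alpha}{r^2+|x|^2}.\label{Nel}
\end{align}

Spohn \cite{Sp87} proposed that the path measure behind \eqref{FK} is diffusive at large times, with diffusion constant $1/m_{\rm eff}$. For \eqref{Fro}, Mukherjee and Varadhan \cite{MV20} identified the infinite-volume measure and proved the central limit theorem, and Dybalski and Spohn \cite{DS20} deduced the relation with the mass. The known extensions need the model to be regular in the infrared. In Hamiltonian terms, $H(0)$ must have a ground state. This fails for \eqref{Nel}, with or without an ultraviolet cutoff, because the particle is surrounded by infinitely many soft bosons. The goal of this article is to remove the infrared restriction.

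\section{The Polaron measure and its large time behavior.}

\subsection{The Polaron measure.}
Let $\Omega$ be the space of continuous paths $\omega:\R\to\R^d$ with $\omega(0)=0$, with the locally uniform topology and two-sided Wiener measure $\P$. Let $\cF_I$ be generated by the increments in an interval $I$.

An \emph{interaction} is any $\sigma$-finite measure $\mu(\d r,\d k)$ on $(0,\infty)\times\R^d$. It stands for the potential $W(r,x)\d r=\int\cos(k\cdot x)\mu(\d r,\d k)$, and the coupling constant is included in $\mu$. For finite $\mu$ and bounded $I$, the \emph{Polaron measure} is
\begin{equation}\label{def}
\hP_{\mu,I}(\d\omega)=\frac1{Z_{\mu,I}}\exp\Big\{\int\mu(\d r,\d k)\int_{[s,s+r]\subset I}\cos\big(k\cdot(\omega(s+r)-\omega(s))\big)\d s\Big\}\P(\d\omega).
\end{equation}
For general $\mu$, it is the weak limit of $\hP_{\mu_n,I}$ along finite $\mu_n\uparrow\mu$. By Proposition \ref{construction}, this limit always exists and does not depend on the cutoffs. For \eqref{Fro} and $I=[-T,T]$ it is the measure of \cite{MV20}, see Section \ref{appendix}. For \eqref{Nel} it is the path measure of the renormalized model.

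Some statements require \emph{one} of the following three conditions.
\begin{itemize}
\item[(H)] \emph{Hamiltonian type:} $\mu(\d r,\d k)=\d r\int_{[0,\infty)}\e^{-\eps r}\rho(\d k,\d\eps)$ for a $\sigma$-finite measure $\rho$. This covers \eqref{FK} for all $v$ and $\eps$.
\item[(G)] \emph{Gaussian mixture:} $W(r,x)\d r=\int\e^{-u^2|x|^2/2}m(\d r,\d u)$ for a $\sigma$-finite measure $m$. That is, $\mu$ is the $m$-mixture of centered Gaussian laws in $k$ with covariance $u^2\mathbf I$.
\item[(C)] $C(\mu):=\int r\min(1,r|k|^2)\,\d\mu<\infty$.
\end{itemize}

\subsection{The large-$T$ limit.}
We address the following questions.
\begin{itemize}
\item Does $\hP_\mu=\lim_{T\to\infty}\hP_{\mu,[-T,T]}$ exist, and is it mixing? This holds for every $\mu$ (Theorem \ref{thm-limit}).
\item Is $(\omega(T)-\omega(-T))/\sqrt{2T}$ asymptotically Gaussian under $\hP_{\mu,[-T,T]}$? This also holds for every $\mu$, with a covariance matrix $\Sigma$ given by an infimum over finite volumes (Theorem \ref{thm-clt}).
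\item Does the rescaled path converge to Brownian motion with covariance $\Sigma$, in finite and infinite volume? It does under (H), (G) or (C) (Theorem \ref{thm-fclt}).
\item When is $\Sigma$ nondegenerate? Theorem \ref{thm-pos} gives a sufficient and a necessary condition. They coincide if $v\in L^2$ and $\eps(k)\ge c\min(1,|k|^2)$ (Corollary \ref{cor-ham}).
\item Is $\Sigma$ the inverse effective mass? It is for radial $v\in L^2$ and radial $\eps(k)\ge c|k|$ (Theorem \ref{thm-mass} and Corollary \ref{cor-ham}).
\end{itemize}

\subsection{Existing methods.}
Betz and Spohn \cite{BS05} proved an invariance principle for \eqref{FK} by the Kipnis--Varadhan method, assuming $\int v^2(1+\eps^{-1}+\eps^{-2})\d k<\infty$. Gubinelli \cite{Gu06} treated bounded potentials at weak coupling. Mukherjee \cite{M22} treated potentials with $\sup_x|W(r,x)|\le C(1+r)^{-\gamma}$, $\gamma>2$, and some singular potentials of finite range. The model \eqref{Nel} has $\gamma=2$.

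The proof in \cite{MV20} rests on a renewal structure for a point process of intervals. Betz and Polzer \cite{BP22} extended it to an invariance principle for nonnegative potentials that are quasi-concave in $x$ and satisfy $\limsup_TZ_{[0,2T]}/Z_{[0,T]}^2<\infty$. For Hamiltonian models, they showed that this growth condition is equivalent to the existence of a ground state overlapping the vacuum. They noted that it fails for the massless Nelson model, and they expected quasi-concavity to be superfluous. For Hamiltonian models we remove both hypotheses. We do not treat potentials that fail to be positive definite, some of which are covered in \cite{BP22,Gu06,M22}.

For a class of models satisfying both (H) and (G), Polzer \cite{Po26} recently proved that $1/m_{\rm eff}$ is at most the limiting mean square displacement. He obtained equality when the vacuum overlap of the ground state is positive and continuous at $P=0$, and recorded the general equality as open. Corollary \ref{cor-ham} establishes it in a class of models that need not have a ground state.

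\subsection{An outline of the proof.}
Let $M$ and $V$ denote the Laplace transform and the variance of a linear functional of the increments. Two inequalities drive the proof. First, $M$ and $V$ increase when interactions are deleted. Cutting $[-T,T]$ into independent blocks of length $L$ then bounds $\log M$ from above, asymptotically, by the Gaussian expression with the variance of one block. Second, $\log M\ge V/2$. Since $V$ is subadditive, the two bounds agree as $L\to\infty$, and the limit is Gaussian. The infinite-volume statement and the effective mass also require control of the interactions between blocks. We represent these by a Poisson process of charges, and show that charges near the ends of a block decouple from its displacement.

The inequalities are not new. The first is due to Ginibre \cite{Gi70} and, in the Gaussian setting, to Fr\"ohlich and Park \cite{FP78}. Existence of a weak limit is a standard consequence of it. The second is a form of the inequality of Regev and Stephens-Davidowitz \cite{RS17} for lattice Gaussians; see also \cite{AHPS21}. Replica inequalities and a saturation argument have recently been used for the planar sine-Gordon field in \cite{Bh26}. The study of the Polaron as a one-dimensional spin system goes back to Spohn \cite{Sp86,Sp87}. Under (G), monotonicity and subadditivity of the variance were derived from the FKG inequality in \cite{BMSV}. Our lower bound on $\Sigma$ combines the dormant periods of \cite{MV20} with the integration by parts used in \cite{Sp87,BS05}.

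\medskip
\noindent\emph{Organization of the article.} Section \ref{sec-ineq} contains the inequalities and Section \ref{sec-blocks} the estimates on blocks. The limit theorems are stated and proved in Section \ref{sec-main}. Section \ref{sec-mass} concerns $\Sigma$ and the effective mass. Section \ref{sec-outlook} lists what remains open, and the Appendix treats the ultraviolet singularities of \eqref{Fro} and \eqref{Nel}.

\section{Correlation inequalities for Polaron measures}\label{sec-ineq}

Throughout, $f,g:\R\to\R^d$ are compactly supported step functions, $\|f\|$ is the $L^2$ norm, and $\omega(f)=\int f\cdot\d\omega$. A function on $\Omega$ is \emph{admissible} if it is continuous and dominated by a finite sum of exponentials $\e^{\omega(f)}$.

A \emph{charge} is a point $z=(s,r,k)\in\R\times(0,\infty)\times\R^d$. It has the interval $[s,s+r]$, and we put $f_z=k\1_{[s,s+r]}$. For a finite measure $J$ on charges, let
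\begin{equation}\label{PJ}
\cH_J(\omega)=\int\cos\omega(f_z)\,J(\d z),\qquad\P_J(\d\omega)=Z_J^{-1}\e^{\cH_J(\omega)}\P(\d\omega).
\end{equation}
This measure is invariant under $\omega\mapsto-\omega$. We write
$$
M_J(f)=\E_J[\e^{\omega(f)}],\qquad\chi_J(f)=\E_J[\cos\omega(f)],\qquad V_J(f)=\E_J[\omega(f)^2].
$$
For independent samples $\omega,\omega'$ from $\P_J$, put $\omega_\pm=(\omega\pm\omega')/2$ and
$$
K_J(F,G)=\E[F(\omega_+)G(\omega_-)],\qquad K_J[F]=K_J(F,F).
$$

\begin{lemma}\label{kernel}
The form $K_J$ is symmetric and positive semidefinite on admissible functions. For $a=\omega(f)$ and $b=\omega(g)$,
\begin{equation}\label{cov}
\begin{aligned}
\Cov_J(\cos a,\cos b)&=2K_J[\sin a\sin b]\ge0,\\
\Cov_J(\cosh a,\cos b)&=-2K_J[\sinh a\sin b]\le0,\\
\Cov_J(a^2,\cos b)&=-4K_J[a\sin b]\le0 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Under $\P\otimes\P$, the paths $\omega_+$ and $\omega_-$ are independent with a common law $\mathbb Q$. Moreover $\cH_J(\omega)+\cH_J(\omega')=2\int\cos\omega_+(f_z)\cos\omega_-(f_z)J(\d z)$. Expanding the exponential gives
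$$
K_J(F,G)=Z_J^{-2}\sum_{n\ge0}\frac{2^n}{n!}\int\E^{\mathbb Q}\Big[F\prod_{i\le n}\cos\omega(f_{z_i})\Big]\,\E^{\mathbb Q}\Big[G\prod_{i\le n}\cos\omega(f_{z_i})\Big]J^{\otimes n}(\d z),
$$
which proves the first claim. For \eqref{cov}, use $\Cov(F,G)=\frac12\E[(F(\omega)-F(\omega'))(G(\omega)-G(\omega'))]$. For $F=\cos a$, $\cosh a$ and $a^2$, the difference $F(\omega)-F(\omega')$ equals $-2\sin a_+\sin a_-$, $2\sinh a_+\sinh a_-$ and $4a_+a_-$, respectively.
\end{proof}

\begin{proposition}\label{construction}
Definition \eqref{PJ} extends to all $\sigma$-finite $J$ so that, whenever $J_n\uparrow J$, we have $\P_{J_n}\to\P_J$ weakly, with convergence of the expectations of admissible functions. Moreover:
\begin{enumerate}
\item[(i)] $M_J(f)$ and $V_J(f)$ are nonincreasing in $J$, and $\chi_J(f)$ is nondecreasing. In particular $M_J(f)\le\e^{\|f\|^2/2}$, $V_J(f)\le\|f\|^2$ and $\chi_J(f)\ge\e^{-\|f\|^2/2}$.
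\item[(ii)] Suppose $J=\sum_jJ_j$, where the charges of $J_j$ lie in $I_j$ and the intervals $I_j$ do not overlap. Then the $\cF_{I_j}$ are independent under $\P_J$, and $\P_J=\P_{J_j}$ on $\cF_{I_j}$.
\item[(iii)] Lemma \ref{kernel} holds for $J$. For finite $J'$, the density $\d\P_{J+J'}/\d\P_J$ is proportional to $\e^{\cH_{J'}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For finite $J,J'$ we have
\begin{equation}\label{deriv}
\frac{\d}{\d\lambda}\E_{J+\lambda J'}[F]=\int\Cov_{J+\lambda J'}\big(F,\cos\omega(f_z)\big)J'(\d z).
\end{equation}
So (i) for finite measures follows from \eqref{cov}. The bound on $M_J$ makes the family $\{\P_J\}$ tight, by Kolmogorov's criterion, and makes every admissible function uniformly integrable.

Let $J$ be $\sigma$-finite and let $J_n\uparrow J$ be finite. If $J'\le J$ is finite, then $J'\wedge J_n\to J'$ in total variation, and so $\lim_nM_{J_n}(f)\le\lim_nM_{J'\wedge J_n}(f)=M_{J'}(f)$. Hence $M_{J_n}(f)$ decreases to the infimum of $M_{J'}(f)$ over all finite $J'\le J$. Together with tightness, this gives a weak limit $\P_J$ that is independent of the sequence. Properties (i)--(iii) pass to the limit; for (iii), note that $\cH_{J'}$ is bounded and continuous. The same argument then applies to $\sigma$-finite $J_n$.
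\end{proof}

By (iii), formula \eqref{deriv} remains valid for $\sigma$-finite $J$. For $\theta>0$ we set
$$
\Phi^\theta_J(f)=\min\big(-\log\chi_J(f),\,\theta/2\big).
$$

\begin{lemma}\label{RSD}
For every $\sigma$-finite $J$, omitting the subscript,
\begin{gather}
M(f+g)M(f-g)\ge M(f)^2M(g)^2,\qquad\chi(f+g)\chi(f-g)\ge\chi(f)^2\chi(g)^2,\label{rsd}\\
M(f)\ge\e^{V(f)/2},\qquad\chi(f)\ge\e^{-V(f)/2},\label{lower}\\
|\Phi^\theta(f+g)-\Phi^\theta(f)|\le\sqrt\theta\,\|g\|.\label{lip}
\end{gather}
\end{lemma}

\begin{proof}
Since $M$ and $\chi$ are even,
$$
K(\e^{2\omega(f_1)},\e^{2\omega(f_2)})=M(f_1+f_2)M(f_1-f_2),\quad K(\cos2\omega(f_1),\cos2\omega(f_2))=\chi(f_1+f_2)\chi(f_1-f_2).
$$
The Cauchy--Schwarz inequality for $K$, with $f_1=(f+g)/2$ and $f_2=(f-g)/2$, gives \eqref{rsd}.

Taking $g=f$ and iterating yields $\log M(f)\ge4^n\log M(2^{-n}f)$, and the right side tends to $V(f)/2$. The same argument applies to $\chi$, which proves \eqref{lower}.

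Finally, $\varphi(t)=-\log\chi(f+tg)$ is smooth and nonnegative. By \eqref{rsd}, $\varphi(t+h)+\varphi(t-h)-2\varphi(t)\le h^2\|g\|^2$, so $\varphi''\le\|g\|^2$. A nonnegative function with this property satisfies $|\varphi'|^2\le2\|g\|^2\varphi$. Thus $|\varphi'|\le\sqrt\theta\|g\|$ wherever $\varphi\le\theta/2$, and \eqref{lip} follows.
\end{proof}

\begin{lemma}\label{charges}
Let $J$ be $\sigma$-finite and $J'$ finite. Let $q=\sum_i\pm f_{z_i}$, where $\{z_i\}$ is a Poisson process with intensity $J'$ and the signs are independent and fair. Then
$$
\chi_{J+J'}(f)\le\exp\Big\{2\int\min(1,r|k|^2)\,\d J'\Big\}\,\E\big[\chi_J(f+q)\big].
$$
\end{lemma}

\begin{proof}
For fixed $\omega$ we have $\E[\e^{i\omega(q)}]=\exp\int(\cos\omega(f_z)-1)\d J'$. Therefore $\chi_{J+J'}(f)=\E[\chi_J(f+q)]/\E[\chi_J(q)]$. By Jensen's inequality, the denominator is at least $\exp\{-\int(1-\chi_J(f_z))\d J'\}$. Finally $1-\chi_J(f_z)\le\min(1,r|k|^2)$ by Proposition \ref{construction}(i).
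\end{proof}

\section{Some estimates on blocks}\label{sec-blocks}

Fix an interaction $\mu$. For an interval $I$, bounded or not, let $J_I$ be the restriction of $\d s\,\mu(\d r,\d k)$ to the charges with $[s,s+r]\subset I$. Then $\hP_{\mu,I}=\P_{J_I}$, and we write $M_I,\chi_I,V_I$ accordingly.

\subsection{The diffusion matrix.}
For $p\in\R^d$, the function $T\mapsto V_{[0,T]}(p\1_{[0,T]})$ is bounded by $|p|^2T$. It is subadditive by Proposition \ref{construction}(i) and (ii). Hence there is a symmetric matrix $0\le\Sigma=\Sigma(\mu)\le\mathbf I$ with
\begin{equation}\label{Sigma}
p\cdot\Sigma p=\lim_{T\to\infty}\frac{V_{[0,T]}(p\1_{[0,T]})}T=\inf_{T>0}\frac{V_{[0,T]}(p\1_{[0,T]})}T .
\end{equation}
Since infima commute, $\Sigma(\mu_n)\downarrow\Sigma(\mu)$ whenever $\mu_n\uparrow\mu$.

\begin{lemma}\label{upper}
Let $f=\sum_jp_j\1_{I_j}$ with non-overlapping intervals $I_j$, and put $f_T=f(\cdot/T)$. Suppose $J^T\ge\sum_jJ_{TI_j}$ and $0\ne\lambda_T\to0$. Then
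\begin{equation}\label{ub}
\limsup_{T\to\infty}\frac{\log M_{J^T}(\lambda_Tf_T)}{\lambda_T^2T}\le\frac12\int f\cdot\Sigma f\,\d t .
\end{equation}
Moreover, for every $p\in\R^d$,
\begin{equation}\label{endpoint}
\lim_{T\to\infty}\frac{\log M_{[0,T]}(\lambda_Tp\1_{[0,T]})}{\lambda_T^2T}=\frac12\,p\cdot\Sigma p .
\end{equation}
\end{lemma}

\begin{proof}
Fix $L$, and cut each $TI_j$ into blocks of length $L$ and a remainder of length less than $L$. Delete all charges that do not lie in a single block. This increases $M$ and makes the pieces independent. The remainders contribute $O(\lambda_T^2)$ to $\log M$. A block in $TI_j$ contributes
$$
\log M_{[0,L]}(\lambda_Tp_j\1_{[0,L]})=\tfrac12\lambda_T^2V_{[0,L]}(p_j\1_{[0,L]})+O(\lambda_T^4).
$$
Letting $T\to\infty$ and then $L\to\infty$ gives \eqref{ub}. The matching lower bound in \eqref{endpoint} follows from \eqref{lower} and \eqref{Sigma}.
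\end{proof}

\subsection{Charges near the ends of a block.}

\begin{lemma}\label{boundary}
Let $g$ and $g'$ be supported in $[0,R]$ and $[-R,0]$, and put $g_L=g+g'(\cdot-L)$. If $L\to\infty$ and $P=P_L$ satisfies $\sqrt LP\to p$, then
$$
\limsup\chi_{[0,L]}\big(P\1_{[0,L]}+g_L\big)\le\e^{-p\cdot\Sigma p/2}.
$$
\end{lemma}

\begin{proof}
By Proposition \ref{construction}(i), we may pass to a subsequence along which $(\omega(P\1_{[0,L]}),\omega(g_L))$ converges in law to a pair $(X,Y)$, with convergence of Laplace transforms. Put $\Psi(a,b)=\log\E[\e^{aX+bY}]$ and $\beta=p\cdot\Sigma p$. By \eqref{endpoint}, $\Psi(a,0)=\beta a^2/2$. By \eqref{rsd},
$$
\Psi(a+h,b)+\Psi(a-h,b)\ge2\Psi(a,b)+\beta h^2,
$$
so $a\mapsto\Psi(a,b)-\beta a^2/2$ is convex. On the other hand, replacing $J_{[0,L]}$ by $J_{[R,L-R]}$ increases $M$, and this gives
$$
\Psi(a,b)\le\beta a^2/2+b^2(\|g\|^2+\|g'\|^2)/2 .
$$
A convex function on $\R$ that is bounded above is constant. Thus $\Psi(a,b)=\beta a^2/2+\Psi(0,b)$, which says that $X$ is Gaussian and independent of $Y$. Hence $\E[\cos(X+Y)]\le\e^{-\beta/2}$.
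\end{proof}

\subsection{Dormant periods.}

\begin{lemma}\label{dormant}
Let $\nu=\nu_1+\nu_2$ be a finite interaction with $B=\int r^2|k|^2\d\nu_2<\infty$. Suppose that
$$
\int\cos(k\cdot x)\,\nu_1(\d r,\d k)=\big(w(r,x)-c\big)\gamma(\d r),
$$
where $c$ is a constant, $\gamma$ is a finite measure, and $w\ge0$ is bounded. Put
$$
A=\limsup_{T\to\infty}\frac1T\,\E^{\hP_{\nu,[0,T]}}\Big[\iint_{[s,s+r]\subset[0,T]}r\,w\big(r,\omega(s+r)-\omega(s)\big)\,\d s\,\gamma(\d r)\Big].
$$
Then $\Sigma(\nu)\ge\e^{-2A}(1+B)^{-1}\mathbf I$.
\end{lemma}

\begin{proof}
Sample $\omega$ from $\hP_{\nu,[0,T]}$. Given $\omega$, sample a Poisson process $\xi$ of intervals $[s,s+r]\subset[0,T]$ with intensity $w(r,\omega(s+r)-\omega(s))\,\d s\,\gamma(\d r)$. The conditional law of $\omega$ given $\xi$ is
$$
Q_\xi(\d\omega)\propto\e^{\cH_2(\omega)}\prod_{[s,s+r]\in\xi}w\big(r,\omega(s+r)-\omega(s)\big)\,\P(\d\omega),
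$$
where $\cH_2$ is the exponent in \eqref{def} for $\nu_2$.

Let $G\subset[0,T]$ be the set of uncovered times. Given $\omega$, a time $t$ belongs to $G$ with probability $\e^{-\Lambda_t}$, where $\Lambda_t$ is the intensity of the intervals covering $t$. The integral $\int_0^T\Lambda_t\,\d t$ is the double integral in the definition of $A$. By Jensen's inequality, $\liminf_T\E|G|/T\ge\e^{-A}$.

Fix $\xi$ and a unit vector $p$, and put $h(t)=p\,|G\cap[0,t]|$. Shifting $\omega$ by $ah$ leaves the product over $\xi$ unchanged. By the Cameron--Martin formula, the law of $\omega+ah$ has the $Q_\xi$-density
$$
R_a=\exp\big\{a\,\omega(p\1_G)-a^2|G|/2+\cH_2(\omega-ah)-\cH_2(\omega)\big\}.
$$
Let $S=\partial_aR_a|_{a=0}$ and $X=p\cdot\omega(T)$. Differentiating $\E^{Q_\xi}[XR_a]=\E^{Q_\xi}[X]+a|G|$ once and $\E^{Q_\xi}[R_a]=1$ twice gives
$$
\E^{Q_\xi}[XS]=|G|,\qquad\E^{Q_\xi}[S^2]=|G|-\E^{Q_\xi}[\partial_h^2\cH_2]\le T(1+B).
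$$
The last step uses $|h(s+r)-h(s)|\le r$. By the Cauchy--Schwarz inequality, $\E^{Q_\xi}[X^2]\ge|G|^2/(T(1+B))$. Averaging over $\xi$ and using \eqref{Sigma} completes the proof.
\end{proof}

\section{The limiting Polaron measure, its mixing and the central limit theorem}\label{sec-main}

We call $\mu$ \emph{stable} if there are finite interactions $\mu_n\uparrow\mu$ and $c<\infty$ such that
\begin{equation}\label{stable}
\limsup_{T\to\infty}\frac1T\log\Big\|\frac{\d\hP_{\mu_n,[0,T]}}{\d\P}\Big\|_{L^2(\P)}\le c\qquad\text{for all }n.
\end{equation}
This holds if $\int\min(1,r|k|^2)\d\mu<\infty$, and in particular if $\int v^2/\eps\,\d k<\infty$ in \eqref{FK}. Indeed, replace $\cos$ by $\cos-1$ in \eqref{def}. Jensen's inequality then bounds the density by $\exp\{T\int\min(1,r|k|^2)\d\mu\}$. The models \eqref{Fro} and \eqref{Nel} are also stable, by Lemma \ref{UV}.

\begin{theorem}[The limiting Polaron measure]\label{thm-limit}
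For every interaction $\mu$, the measures $\hP_{\mu,[-T,T]}$ converge weakly to $\hP_\mu:=\P_{J_\R}$ as $T\to\infty$. The increments under $\hP_\mu$ are stationary and mixing. If $\mu$ is stable, then on $\cF_A$, for any bounded interval $A$, the densities with respect to $\P$ converge in $L^2(\P)$. In particular, the convergence then holds locally in total variation.
\end{theorem}

\begin{theorem}[The central limit theorem]\label{thm-clt}
For every interaction $\mu$, the law of $(\omega(T)-\omega(-T))/\sqrt{2T}$ under $\hP_{\mu,[-T,T]}$ converges, with all moments, to $N(0,\Sigma)$, where $\Sigma$ is given by \eqref{Sigma}. If $\sqrt T\ll a_T\ll T$, then $(\omega(T)-\omega(-T))/a_T$ satisfies a large deviation principle with speed $a_T^2/(2T)$ and rate function $x\mapsto\sup_p(p\cdot x-\frac12p\cdot\Sigma p)$.
\end{theorem}

\begin{theorem}[The invariance principle]\label{thm-fclt}
Let $\mu$ satisfy one of {\rm(H)}, {\rm(G)} or {\rm(C)}, and suppose
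\begin{equation}\label{sandwich}
J_{[-T,0]}+J_{[0,T]}\le J^T\le J_\R .
\end{equation}
Then the law of $(\omega(Tt)/\sqrt T)_{t\in[-1,1]}$ under $\P_{J^T}$ converges weakly to that of two-sided Brownian motion with covariance $\Sigma$. In particular, this holds under $\hP_{\mu,[-T,T]}$ and under $\hP_\mu$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm-limit}.}
The convergence is Proposition \ref{construction}. Stationarity holds because $J_\R$ is shift invariant.

\smallskip\noindent\textbf{Step 1: mixing.}
Let $f,g$ be supported in a bounded interval $I$, and put $g_a=g(\cdot-a)$. For $a>|I|$, keeping only the charges in $I$ and in $I+a$ gives $M_\R(f\pm g_a)\le M_I(f)M_I(g)$. Letting $I\uparrow\R$, we obtain
$$
\limsup_{a\to\infty}M_\R(f\pm g_a)\le M_\R(f)M_\R(g).
$$
By \eqref{rsd}, $M_\R(f+g_a)M_\R(f-g_a)\ge M_\R(f)^2M_\R(g)^2$. Therefore $M_\R(f+g_a)\to M_\R(f)M_\R(g)$. So any finite family of increments is asymptotically independent of the distant shifts of any other such family. Bounded continuous functions of finitely many increments are dense in $L^2(\hP_\mu)$, and mixing follows.

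\smallskip\noindent\textbf{Step 2: convergence of densities.}
Say that $F$ is of \emph{positive type} if it is a mixture of functions $\cos\omega(f)$ with respect to a finite positive measure. This class is closed under products, and it contains $\e^{\cH_J}$ for finite $J$. It is also closed under $\E^\P[\,\cdot\,|\cF_A]$, since
$$
\E^\P[\cos\omega(f)\,|\,\cF_A]=\e^{-\|f\1_{A^c}\|^2/2}\cos\omega(f\1_A).
$$
By \eqref{cov}, functions of positive type are positively correlated under $\P_J$, and their expectations are nondecreasing in $J$.

For finite $J$, the density $\rho_J$ of $\P_J$ on $\cF_A$ is thus of positive type. For finite $J\le J'$ we get $\langle\rho_{J'},\rho_J\rangle=\E_{J'}[\rho_J]\ge\E_J[\rho_J]=\|\rho_J\|_2^2$, with inner products in $L^2(\P)$. Hence
\begin{equation}\label{pyth}
\|\rho_{J'}-\rho_J\|_2^2\le\|\rho_{J'}\|_2^2-\|\rho_J\|_2^2 .
\end{equation}

Let $F$ be the density of $\hP_{\mu_n,I}$ on $\cF_A$, where $I\supset A$ is bounded. Let $F_1,\dots,F_N$ be its shifts by $|A|,\dots,N|A|$; these are independent under $\P$. Let $I_N$ be the convex hull of the corresponding shifts of $I$. Monotonicity, positive correlation and the Cauchy--Schwarz inequality give
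$$
\|F\|_2^{2N}\le\prod_{i\le N}\E^{\hP_{\mu_n,I_N}}[F_i]\le\E^{\hP_{\mu_n,I_N}}\Big[\prod_{i\le N}F_i\Big]\le\Big\|\frac{\d\hP_{\mu_n,I_N}}{\d\P}\Big\|_2\|F\|_2^N .
$$
Letting $N\to\infty$ and using \eqref{stable}, we find $\|F\|_2\le\e^{c|A|}$ for all $n$ and $I$. By \eqref{pyth}, the densities converge in $L^2(\P)$ as $n\to\infty$ with $I$ fixed. The limits again satisfy \eqref{pyth} and the same norm bound, so they converge as $I\uparrow\R$. \qed

\subsection{Proof of Theorem \ref{thm-clt}.}
Apply \eqref{endpoint} on an interval of length $2T$. The choice $\lambda=(2T)^{-1/2}$ gives convergence of the Laplace transforms to that of $N(0,\Sigma)$. The choice $\lambda=a_T/(2T)$ and the G\"artner--Ellis theorem give the second statement. \qed

\subsection{Proof of Theorem \ref{thm-fclt}.}
The main point is to show that
\begin{equation}\label{V}
\liminf_{T\to\infty}\frac{V_\R(p\1_{[0,T]})}T\ge p\cdot\Sigma p\qquad\text{for all }p\in\R^d.
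\end{equation}

\smallskip\noindent\textbf{Step 1: \eqref{V} under (C).}
Put $\theta=|p|^2>0$ and $P=p/\sqrt T$. Write $J_\R=J^0+J^\times$, where $J^\times$ consists of the charges whose interval has $0$ or $T$ in its interior. Then $\int\min(1,r|k|^2)\d J^\times\le2C(\mu)$.

Let $S_R=\{r\le R,\ r|k|^2\ge1/R\}$. The measure $\1_{S_R}J^\times$ is finite. Take any finite $J'$ with $\1_{S_R}J^\times\le J'\le J^\times$. Split the function $q$ of Lemma \ref{charges} as $q'+q''$, where $q'$ collects the charges in $S_R$. For $T>2R$, the function $q'\1_{[0,T]}$ has the form $g_T$ of Lemma \ref{boundary}, with a random pair $(g,g')$ whose law does not depend on $T$.

Put $\eta_R=2\int_{S_R^c}r\min(1,r|k|^2)\d\mu$, which tends to $0$ as $R\to\infty$. With probability at least $1-\eta_R$, no charge of $q''$ has $r|k|^2>1$. The squared norm of the sum of its other charges has mean at most $\eta_R$. So $\|q''\|>\delta$ has probability at most $\eta_R(1+\delta^{-2})$.

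Under $\P_{J^0}$, the increments inside and outside $[0,T]$ are independent, and $0<\chi\le1$. Lemma \ref{charges} and \eqref{lip} therefore give
$$
\chi_{J^0+J'}(P\1_{[0,T]})\le\e^{4C(\mu)}\Big(\e^{\sqrt\theta\delta}\,\E\exp\big\{-\Phi^\theta_{[0,T]}(P\1_{[0,T]}+g_T)\big\}+\eta_R(1+\delta^{-2})\Big).
$$
Let $J'\uparrow J^\times$. Then let $T\to\infty$, using Lemma \ref{boundary}, Fatou's lemma and $p\cdot\Sigma p\le\theta$. Finally let $R\to\infty$ and $\delta\to0$. The result is
$$
\limsup_{T\to\infty}\chi_\R(P\1_{[0,T]})\le\exp\big\{4C(\mu)-p\cdot\Sigma p/2\big\}.
$$
By \eqref{lower}, the left side of \eqref{V} is at least $p\cdot\Sigma p-8C(\mu)$. Replacing $p$ by $np$ and letting $n\to\infty$ proves \eqref{V}.

\smallskip\noindent\textbf{Step 2: \eqref{V} under (H) or (G).}
Choose finite $\mu_n\uparrow\mu$ of the same type with $\int r\,\d\mu_n<\infty$. Under (H), take finite $\rho_n\uparrow\rho$ and replace $\eps$ by $\eps+1/n$. Under (G), truncate $m$. Let $v_n(t)$ be the variance of $p\cdot\omega(t)$ under $\hP_{\mu_n}$. We claim that
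\begin{equation}\label{sub}
v_n(2t)\le2v_n(t).
\end{equation}

Under (H), this is reflection positivity. Put $\check\omega(s)=\omega(-s)$. Under $\P$, the paths $\omega$ and $\check\omega$ on $[0,T]$ are independent Brownian motions. In \eqref{def} with $I=[-T,T]$, the charges on the two sides of $0$ give the same functional of $\omega$ and of $\check\omega$. The charges crossing $0$ give a mixture of terms
$$
\int_0^T\!\!\int_0^T\e^{-\eps(s+t)}\cos\big(k\cdot(\omega(t)-\check\omega(s))\big)\d s\,\d t=F_1(\omega)F_1(\check\omega)+F_2(\omega)F_2(\check\omega),
$$
where $F_1,F_2$ are the real and imaginary parts of $\int_0^T\e^{-\eps t+ik\cdot\omega(t)}\d t$. Expanding as in Lemma \ref{kernel} shows that $p\cdot\omega(t)$ and $p\cdot\omega(-t)$ have nonnegative covariance for $t\le T$. Letting $T\to\infty$ gives \eqref{sub}.

Under (G), expanding the exponential as in \cite{MV20} writes $\hP_{\mu_n,[-T,T]}$ as a mixture of centered Gaussian laws. Their coordinates are independent, with precision form $\int|h'|^2+\sum_iu_i^2|h(t_i)-h(s_i)|^2$. This is the energy of an electrical network. The variance of a coordinate of $\omega(t)-\omega(s)$ is the effective resistance between $s$ and $t$, which satisfies the triangle inequality. Averaging and letting $T\to\infty$ gives \eqref{sub}.

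Each $\mu_n$ satisfies (C). By \eqref{sub} and Step 1,
$$
\frac{v_n(t)}t\ge\lim_{j\to\infty}\frac{v_n(2^jt)}{2^jt}\ge p\cdot\Sigma(\mu_n)p\ge p\cdot\Sigma(\mu)p .
$$
Letting $n\to\infty$ gives $V_\R(p\1_{[0,t]})\ge t\,p\cdot\Sigma p$ for every $t$, and hence \eqref{V}.

\smallskip\noindent\textbf{Step 3: conclusion.}
Fix a finite partition of $[-1,1]$ that has $0$ as a division point, and consider the step functions $f$ adapted to it. By \eqref{lower} and \eqref{ub}, every limit point of the quadratic forms $f\mapsto V_\R(f_T)/T$ is at most $\int f\cdot\Sigma f$. By \eqref{V} and stationarity, equality holds when $f$ is supported on a single cell. A positive semidefinite form that vanishes on a spanning set is zero. Therefore $V_\R(f_T)/T\to\int f\cdot\Sigma f$ for all such $f$.

Now \eqref{sandwich} and \eqref{lower} give $\log M_{J^T}(f_T/\sqrt T)\ge V_\R(f_T)/(2T)$, while \eqref{ub} gives the matching upper bound. So the finite-dimensional distributions converge. Tightness follows from Proposition \ref{construction}(i). \qed

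\section{The diffusion matrix and the effective mass}\label{sec-mass}

\begin{theorem}[Nondegeneracy]\label{thm-pos}
\begin{enumerate}
\item[(i)] We have $p\cdot\Sigma p<|p|^2$ unless $k\cdot p=0$ holds $\mu$-almost everywhere.
\item[(ii)] Under {\rm(C)}, $\Sigma\ge\e^{-4C(\mu)}(1+C(\mu))^{-1}\mathbf I$.
\item[(iii)] For the models \eqref{Fro} and \eqref{Nel}, without cutoffs and for every $\alpha>0$, we have $\Sigma=\sigma^2\mathbf I$ with $0<\sigma^2<1$.
\item[(iv)] Suppose {\rm(H)} or {\rm(G)} holds and $\Sigma$ is invertible. Then for every $\kappa>0$ there is $r_0$ such that $\int_{\{r\ge r_0,\ r|k|^2\le\kappa\}}r^2|k|^2\,\d\mu<\infty$.
\end{enumerate}
\end{theorem}

By Proposition \ref{construction}, $T\mapsto-\log\chi_{[0,T]}(P\1_{[0,T]})$ is nonnegative and subadditive. So we can define
$$
\cE(P)=-\lim_{T\to\infty}\frac1T\log\chi_{[0,T]}(P\1_{[0,T]}).
$$
By \eqref{FK}, this is the difference between the bottoms of the vacuum spectral measures of $H(P)$ and $H(0)$. If $v$ and $v/\sqrt\eps$ are in $L^2$ and $v\neq0$ almost everywhere, the Perron--Frobenius theorem identifies it with $E(P)-E(0)$; see for instance \cite{Po26}.

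\begin{theorem}[The effective mass]\label{thm-mass}
For every interaction, $0\le\cE(P)\le\frac12P\cdot\Sigma P$. Suppose in addition that, for all $R$ and some $\lambda>0$,
\begin{equation}\label{subsonic}
\int_{\{r\le R\}}r\,\d\mu<\infty,\qquad\int_{\{r>1\}}r^2|k|^2\e^{\lambda r|k|}\,\d\mu<\infty .
\end{equation}
Then $\cE(P)=\frac12P\cdot\Sigma P+o(|P|^2)$ as $P\to0$.
\end{theorem}

\begin{corollary}\label{cor-ham}
Let $\mu=v(k)^2\e^{-\eps(k)r}\d r\,\d k$ with $v\in L^2(\R^d)$, and let $c>0$.
\begin{enumerate}
\item[(i)] If $\eps(k)\ge c\min(1,|k|^2)$, then $\Sigma$ is invertible if and only if
\begin{equation}\label{crit}
\int_{|k|\le1}\frac{v(k)^2|k|^2}{\eps(k)^3}\,\d k<\infty .
\end{equation}
\item[(ii)] If $v$ and $\eps$ are radial and $\eps(k)\ge c|k|$, then $\Sigma=\sigma^2\mathbf I$ and $\cE(P)=\frac12\sigma^2|P|^2+o(|P|^2)$. That is, $1/m_{\rm eff}=\sigma^2$.
\end{enumerate}
\end{corollary}

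In particular, the massless Nelson model with a radial ultraviolet cutoff and no infrared cutoff has a finite effective mass, equal to $1/\sigma^2$, at every coupling.

\subsection{Proof of Theorem \ref{thm-pos}.}
(i) Take $T$ large and a finite $J\le J_{[0,T]}$ that gives positive mass to $\{k\cdot p\ne0\}$. By \eqref{deriv}, the derivative of $V_{\lambda J}(p\1_{[0,T]})$ at $\lambda=0$ is $-\int(r\,k\cdot p)^2\e^{-r|k|^2/2}\d J<0$. By monotonicity, $V_{[0,T]}(p\1_{[0,T]})<T|p|^2$, and \eqref{Sigma} gives the claim.

(ii) Let $\nu\le\mu$ be finite, and let $\nu_1$ be its restriction to $\{r|k|^2>1\}$. Lemma \ref{dormant} applies with $\gamma(\d r)=\nu_1(\d r,\R^d)$, $c=1$ and $0\le w\le2$. Then $A\le2C(\mu)$ and $B\le C(\mu)$. Let $\nu\uparrow\mu$.

(iii) Rotation invariance and (i) give $\Sigma=\sigma^2\mathbf I$ with $\sigma^2<1$. We apply Lemma \ref{dormant} with $c=0$ to the cutoff interactions $\mu_n$ of the Appendix, whose potentials $W_n$ are nonnegative. For \eqref{Fro}, take $\nu_2=0$. For \eqref{Nel}, let $\nu_2$ be the part with $r>1$, so that $B\le6\alpha$.

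In both cases, the potential $W$ of $\nu_1$ satisfies $rW(r,x)\le\phi(r)/|x|$, with $\phi(r)=\alpha\e^{-r/2}$ and $\phi=\frac\alpha2\1_{(0,1]}$ respectively. Let $U=\iint_{0\le s<t\le T}\phi(t-s)|\omega(t)-\omega(s)|^{-1}\d s\,\d t$. By the Jensen and Cauchy--Schwarz inequalities,
$$
\E^{\hP_{\mu_n,[0,T]}}[U]\le\log\Big\|\frac{\d\hP_{\mu_n,[0,T]}}{\d\P}\Big\|_2+\frac12\log\E^\P[\e^{2U}].
$$
By Lemma \ref{UV}, $A$ is therefore bounded uniformly in $n$. Hence $\sigma^2>0$.

(iv) Let $J^0=J_{[-T,0]}+J_{[0,T]}$. Let $J^*$ be the part of $J_{[-T,T]}$ with $s<0<s+r$, $T/2\le r<T$ and $r|k|^2\le\kappa$. Put $a_i=\omega(e_i\1_{[-T,T]})$, where $e_1,\dots,e_d$ is the standard basis. We claim that there is $c>0$ such that, for all large $T$, all $J$ with $J^0\le J\le J_\R$, and all charges $z$ satisfying the constraints of $J^*$,
\begin{equation}\label{claim}
\sum_iK_J\big(a_i\sin\omega(f_z),1\big)^2\ge c\,T^2|k|^2 .
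\end{equation}
If not, there is a sequence $T\to\infty$ along which the left side is $o(T^2|k|^2)$. We may assume that $s/T$ converges, $r/T\to\tau\ge\frac12$, $\sqrt T|k|\to\ell<\infty$ and $k/|k|\to u$. By Theorem \ref{thm-fclt}, the rescaled path $\omega_+$ converges to Brownian motion with covariance $\Sigma/2$. Uniform integrability and Gaussian integration by parts give
$$
\frac{K_J(a_i\sin\omega(f_z),1)}{T|k|}\longrightarrow\frac\tau2\,(e_i\cdot\Sigma u)\,\e^{-\tau\ell^2u\cdot\Sigma u/4}.
$$
Since $\Sigma u\ne0$, this is a contradiction, and \eqref{claim} holds.

Now $K_J[F]\ge K_J(F,1)^2$. Thus \eqref{deriv}, \eqref{cov} and \eqref{claim} give, for finite $J'\le J^*$,
$$
\sum_i\E_{J^0+J'}[a_i^2]\le\sum_i\E_{J^0}[a_i^2]-4c\int T^2|k|^2\,\d J'.
$$
Put $D(T)=T^{-1}\sum_iV_{[0,T]}(e_i\1_{[0,T]})$ and let $J'\uparrow J^*$. For each $r$, the admissible values of $s$ form an interval of length at least $T/2$. By monotonicity we obtain
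$$
D(T)-D(2T)\ge c\int_{\{T/2\le r<T,\ r|k|^2\le\kappa\}}r^2|k|^2\,\d\mu .
$$
Summing over large dyadic $T$ proves (iv). \qed

\subsection{Proof of Theorem \ref{thm-mass}.}
The upper bound follows from \eqref{lower} and \eqref{Sigma}. Assume \eqref{subsonic}, which implies $C(\mu)<\infty$, and put
$$
B_R=\int_{\{r>R\}}r^2|k|^2\e^{\lambda r|k|}\d\mu .
$$
Fix $\theta>0$ and $R\ge\max(1,3\theta/\lambda^2)$. Let $P\to0$ along a sequence with $P/|P|\to u$. Set $L=\theta/|P|^2$; we may assume $L>2R$.

\smallskip\noindent\textbf{Step 1: decomposition.}
Cut $[0,NL]$ into blocks $I_1,\dots,I_N$ of length $L$, and write $J_{[0,NL]}=\sum_jJ_{I_j}+J^\times$. For $F\ge0$,
\begin{equation}\label{cross}
\int F(r,k)\,\d J^\times\le N\int_{\{r\le NL\}}\min(r,L)F(r,k)\,\d\mu .
\end{equation}
In particular $J^\times$ is finite. Apply Lemma \ref{charges} with $J'=J^\times$, and split $q=q'+q''$ into the charges with $r\le R$ and those with $r>R$. The two parts are independent. By Proposition \ref{construction}(ii) and \eqref{lip},
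\begin{equation}\label{split}
\chi_{[0,NL]}(P\1_{[0,NL]})\le\e^{2C(\mu)N}\;\E\Big[\prod_{j\le N}\e^{-\Phi^\theta_{I_j}((P+q')\1_{I_j})}\Big]\;\E\big[\e^{\sqrt\theta Y}\big],\qquad Y=\sum_{j\le N}\|q''\1_{I_j}\|.
\end{equation}

\smallskip\noindent\textbf{Step 2: short charges.}
The function $q'$ is a sum of independent pieces, one at each interior block boundary. Up to translation, their common law does not depend on $L$. Bound the factors $j=1$ and $j=N$ in \eqref{split} by $1$, and apply the Cauchy--Schwarz inequality to the products over even and odd $j$. Each of these products has independent factors. So the first expectation in \eqref{split} is at most $a_L^{(N-2)/2}$, where
$$
a_L=\E\exp\big\{-2\Phi^\theta_{[0,L]}(P\1_{[0,L]}+g_L)\big\}.
$$
Here $g_L$ is as in Lemma \ref{boundary}, with a random pair $(g,g')$ whose law is fixed. Since $\sqrt LP\to\sqrt\theta u$, that lemma and Fatou's lemma give $\limsup a_L\le\e^{-\theta\,u\cdot\Sigma u}$.

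\smallskip\noindent\textbf{Step 3: long charges.}
The signs are independent and fair, so \eqref{cross} gives $\E\|q''\|^2\le NB_R$. Hence $\E Y\le N\sqrt{B_R}$.

An interval of length $r$ meets at most $r/L+2\le3r/\min(r,L)$ blocks. By the Cauchy--Schwarz inequality, adding a charge $z$ with $r>R$ changes $\sqrt\theta Y$ by at most
$$
b(z)=r|k|\sqrt{3\theta/\min(r,L)}\le\lambda r|k| .
$$
We use the following standard bound. If adding a point $z$ to a Poisson process of intensity $J'$ changes a functional $X$ by at most $b(z)$, then
$$
\log\E[\e^{X-\E X}]\le\int(\e^b-1-b)\,\d J'.
$$
Indeed, by the Poisson Clark--Ocone formula (see \cite{Wu00}), $X-\E X$ is a compensated Poisson integral with a predictable integrand bounded by $b$, and the exponential supermartingale gives the bound. Since $\e^b-1-b\le\frac12b^2\e^b$, it follows from \eqref{cross} that
$$
\E\big[\e^{\sqrt\theta Y}\big]\le\exp\big\{N\big(\sqrt{\theta B_R}+\tfrac32\theta B_R\big)\big\}.
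$$

\smallskip\noindent\textbf{Step 4: conclusion.}
Insert Steps 2 and 3 into \eqref{split}, take logarithms, and divide by $NL|P|^2=N\theta$. Letting $N\to\infty$ and then $P\to0$ yields
$$
\liminf\frac{\cE(P)}{|P|^2}\ge\frac12u\cdot\Sigma u-\frac{2C(\mu)}\theta-\sqrt{\frac{B_R}\theta}-\frac32B_R .
$$
Let $R\to\infty$ and then $\theta\to\infty$. \qed

\subsection{Proof of Corollary \ref{cor-ham}.}
(i) We have
$$
C(\mu)\le\int_{|k|>1}v^2\eps^{-2}\,\d k+2\int_{|k|\le1}v^2|k|^2\eps^{-3}\,\d k,
$$
and the first term is finite. So \eqref{crit} implies invertibility, by Theorem \ref{thm-pos}(ii).

Conversely, apply Theorem \ref{thm-pos}(iv) with $\kappa=2/c$. If $|k|\le1$ and $\eps(k)\le1/r_0$, then every $r\in[1/\eps,2/\eps]$ satisfies $r\ge r_0$ and $r|k|^2\le\kappa$. Integrating over these $r$ shows that the part of \eqref{crit} with $\eps\le1/r_0$ is finite. The remaining part is finite because $v\in L^2$.

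(ii) Rotation invariance gives $\Sigma=\sigma^2\mathbf I$. If \eqref{crit} holds, then \eqref{subsonic} holds with $\lambda=c/2$, and Theorem \ref{thm-mass} applies. If \eqref{crit} fails, then $\sigma^2=0$ by (i), and the general bound in Theorem \ref{thm-mass} gives $\cE\equiv0$. \qed

\section{Outlook}\label{sec-outlook}

Several questions remain open. We have not decided whether the central limit theorem under $\hP_\mu$ holds for interactions that satisfy none of (H), (G) and (C). The proof of Theorem \ref{thm-fclt} shows that \eqref{V} is all that is needed. When $\eps(k)\ll|k|^2$ near zero, the sufficient and the necessary conditions in Theorem \ref{thm-pos} differ, and the positivity of $\Sigma$ is expected to depend on the coupling; compare \cite{Sp86}. The equality in Theorem \ref{thm-mass} needs an ultraviolet cutoff, so for \eqref{Nel} without cutoff we obtain only $\cE(P)\le\frac12\sigma^2|P|^2$. Finally, our arguments give no rate of mixing.

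\section{Appendix}\label{appendix}

For the models \eqref{Fro} and \eqref{Nel}, let $\mu_n=\e^{-|k|/n}\mu$. These interactions are finite, and their potentials are, respectively,
$$
W_n(r,x)=\frac{\alpha\e^{-r}}{|x|}\cdot\frac2\pi\arctan(n|x|)\qquad\text{and}\qquad W_n(r,x)=\frac{\alpha}{(r+1/n)^2+|x|^2}.
$$
The next lemma is essentially known, and its proof follows the method of Bley and Thomas \cite{BT17}. We include it for completeness.

\begin{lemma}\label{UV}
Let $d=3$, and let $\phi\ge0$ be nonincreasing with $\int_0^\infty\phi(r)(1+r^{-1/2})\d r<\infty$. Then there is $C_\phi<\infty$ such that
\begin{equation}\label{coulomb}
\log\E^\P\exp\Big\{\iint_{0\le s<t\le T}\frac{\phi(t-s)}{|\omega(t)-\omega(s)|}\,\d s\,\d t\Big\}\le C_\phi T\qquad\text{for all }T>0.
\end{equation}
Moreover, the models \eqref{Fro} and \eqref{Nel} satisfy \eqref{stable} with the cutoffs $\mu_n$.
\end{lemma}

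\begin{proof}
Let $\nu=\psi(r,|k|)\d r\,\d k$ be finite, with $\psi$ nonincreasing in $r$ and $\int|k|\,\d\nu<\infty$. Let $\cH$ be the exponent in \eqref{def} for $\nu$ and $I=[0,T]$. By the Clark--Ocone formula, $\cH-\E\cH=\int_0^TU_t\cdot\d\omega(t)$, where
$$
U_t=-\int_{\{0<s<t<s+r<T\}}k\,\sin\big(k\cdot(\omega(t)-\omega(s))\big)\,\e^{-|k|^2(s+r-t)/2}\,\d s\,\nu(\d r,\d k).
$$
The average over the direction of $k$ produces the spherical Bessel function $j_1$, and $|j_1(x)|\le C\min(x,1/x)$. Put $\tau=t-s$ and $y_\tau=|\omega(t)-\omega(t-\tau)|$. Bounding $\psi(r,\cdot)$ by $\psi(\tau,\cdot)$ and integrating over $r>\tau$ gives
\begin{equation}\label{drift}
|U_t|\le8\pi\int_0^t\d\tau\int_0^\infty\kappa\,\psi(\tau,\kappa)\,|j_1(\kappa y_\tau)|\,\d\kappa .
\end{equation}
Also, the Cauchy--Schwarz inequality and the exponential martingale give
\begin{equation}\label{expmart}
\Big\|\frac{\d\hP_{\nu,[0,T]}}{\d\P}\Big\|_2^2\le\E\big[\e^{2(\cH-\E\cH)}\big]\le\Big(\E\exp\Big\{8\int_0^T|U_t|^2\d t\Big\}\Big)^{1/2}.
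\end{equation}

First take $\psi=\phi(r)\e^{-\kappa/n}/(2\pi^2\kappa^2)$. Since $\int_0^\infty|j_1(x)|\d x/x<\infty$, \eqref{drift} gives $|U_t|\le C\int\phi$, uniformly in $n$. By \eqref{expmart}, the model \eqref{Fro} is stable. Moreover $\E\cH\le T\int\phi(r)r^{-1/2}\d r$, and the potentials increase to $\phi(r)/|x|$ as $n\to\infty$. Monotone convergence then proves \eqref{coulomb}. It also shows that, for \eqref{Fro}, our $\hP_{\mu,[-T,T]}$ is the measure of \cite{MV20}.

For \eqref{Nel}, the part of $\mu_n$ with $r>1$ has mass at most $\alpha$. It changes $\cH-\E\cH$ by at most $2\alpha T$. For the part with $r\le1$, we have $\kappa\psi\le\alpha\e^{-\kappa r}\1_{\{r\le1\}}$. Using $|j_1(x)|\le Cx^{-1/2}$ in \eqref{drift}, and then the Cauchy--Schwarz inequality, we obtain
$$
|U_t|^2\le C\alpha^2\Big(\int_0^{t\wedge1}\frac{\d\tau}{\sqrt{\tau y_\tau}}\Big)^2\le C'\alpha^2\int_0^{t\wedge1}\frac{\tau^{-1/4}}{y_\tau}\,\d\tau .
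$$
Now \eqref{expmart} and \eqref{coulomb}, with $\phi$ a multiple of $r^{-1/4}\1_{\{r\le1\}}$, show that \eqref{Nel} is stable.
\end{proof}

\end{document}
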